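\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\alph{enumi})}

\newcommand\ol{\overline}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Bub{\mathrm{Bub}}
\newcommand\es{\mathrm{es}}
\newcommand\dis{\mathrm{dis}}
\newcommand\sB{\mathcal B}
\newcommand\sF{\mathcal F}
\newcommand\sG{\mathcal G}
\newcommand\sH{\mathcal H}
\newcommand\PP{\mathbb P}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\id{\mathbf 1}
\newcommand\oo{\infty}
\newcommand\si{\sigma}
\newcommand\Si{\Sigma}
\newcommand\Ga{\Gamma}
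\newcommand\g{\gamma}
\newcommand\de{\delta}
\newcommand\om{\omega}
\newcommand\eps{\epsilon}
\newcommand\al{\alpha}

\title[Mean-field behaviour of self-avoiding walks]{Mean-field behaviour of self-avoiding walks on non-amenable graphs and solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Self-avoiding walk, connective constant, bubble condition, critical exponent, non-amenable graph, Cayley graph, bridge decomposition}
\subjclass[2010]{05C30, 82B20, 60K35}

\begin{document}

\begin{abstract}
Let $\si_n$ be the number of $n$-step self-avoiding walks from a vertex of a transitive graph with connective constant $\mu$. We prove the bubble condition, and the bounds $\mu^n\le\si_n\le C\mu^n$, for every non-amenable transitive graph. This confirms a conjecture of Hutchcroft. We prove the same for a class of amenable graphs that includes all Cayley graphs of solvable groups of exponential growth. It follows that the susceptibility exponent equals $1$ on every Cayley graph of every linear group of exponential growth. The proofs need no small parameter. They rest on a gluing theorem, in which pieces of self-avoiding walks are reassembled using random joints of logarithmic length.
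\end{abstract}

\maketitle

\section{Introduction, and summary of results}

The number $\si_n$ of $n$-step self-avoiding walks (SAWs) from a vertex of an infinite transitive graph $G$ satisfies $\mu^n\le\si_n\le\mu^{n+o(n)}$, where $\mu$ is the connective constant. While $\mu$ is sensitive to the local structure of $G$, the correction $\si_n\mu^{-n}$ is believed to be governed by large-scale geometry alone. In particular, once the dimension of $G$ exceeds four, one expects the \emph{mean-field bounds}
\begin{equation}\label{eq:mf}
\mu^n\le\si_n\le C\mu^n,\qquad n\ge0.
\end{equation}
These say that the critical exponent $\gamma$ equals $1$, and that the concatenation of two independent uniform SAWs is self-avoiding with probability bounded away from zero.

Our main results (Theorems \ref{thm:A} and \ref{thm:B}) establish \eqref{eq:mf} for
\begin{enumerate}
\item every non-amenable transitive graph, and
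\item every Cayley graph of a so-called \emph{dilating} group.
\end{enumerate}
The dilating groups include all finitely generated, virtually solvable groups of exponential growth. Examples are the lamplighter groups $\ZZ_2\wr\ZZ^n$, the Baumslag--Solitar groups $\mathrm{BS}(1,m)$ with $m\ge2$, and the lattices in Sol. By the Tits alternative, (a) and (b) together cover all finitely generated linear groups of exponential growth, with arbitrary finite generating sets.

Hammersley and Welsh \cite{HW} proved that $\si_n\le e^{C\sqrt n}\mu^n$ on $\ZZ^d$. Grimmett and Li \cite{GL} extended this bound to graphs with a unimodular graph height function, and deduced from it their locality theorem for $\mu$. Their paper is the starting point of this one.

The sharp bounds \eqref{eq:mf} were proved for $\ZZ^d$ with $d\ge5$ by Hara and Slade \cite{HS}, using the lace expansion. Nachmias and Peres \cite{NP} proved them for non-amenable graphs of sufficiently large girth or sufficiently small spectral radius. For free products and graphs with several ends see \cite{GM,LLP}, and for tessellations of the hyperbolic plane see \cite{MW,Pan}. The closest antecedent of the present work is that of Hutchcroft \cite{Hut}, who proved \eqref{eq:mf} whenever $\Aut(G)$ has a transitive non-unimodular subgroup. He conjectured that \eqref{eq:mf} holds on all non-amenable transitive graphs, and suggested that quintic volume growth might suffice. Result (a) proves the conjecture. Result (b) verifies the suggestion for a large class of amenable graphs; we know of no earlier proof of \eqref{eq:mf} on one-ended amenable graphs that is not perturbative. Our arguments say nothing about graphs of subexponential growth, and they do not reach every amenable graph of exponential growth.

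For non-amenable graphs we prove more, namely that the two-point function remains a bounded operator on $\ell^2$ beyond the critical point. The corresponding conjecture of Hutchcroft for percolation is the subject of the recent preprint \cite{OAI}, which is not used here.

Here is an outline of the method. We attach two numbers to a random walk whose increments are finite paths. Its \emph{gain} is the rate at which its endpoint spreads out. Its \emph{cost} is the exponential rate at which the probability of a typical trajectory, with loops removed, exceeds the critical weight $\mu^{-\text{length}}$. The cost is never negative, by the definition of $\mu$. We cut SAWs into pieces of length at most $M$, at vertices from which the random walk can escape, and we join the pieces by stretches of the random walk of length $O(\log M)$. The outcome is a new random walk. Its gain and cost are essentially those of the joints, except that the logarithm of the total weight of the pieces is subtracted from the cost.

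If the operator bound were false on a non-amenable graph, this construction would lower the ratio of cost to gain by an absolute constant, and finitely many repetitions would produce a negative cost. For dilating groups, we use bridges to make the ratio small from the outset. The same construction then shows that long pieces nearly always contain a joint, so that their endpoints are well spread.

Notation is collected in Section \ref{sec:not}, and the main theorems are stated in Section \ref{sec:main}. The gluing theorem is formulated in Section \ref{sec:chains} and proved in Section \ref{sec:glue}. Non-amenable graphs are treated in Section \ref{sec:pfA}, and dilating groups in Sections \ref{sec:crit} and \ref{sec:bridge}.

\section{Notation and background}\label{sec:not}

Let $\sG$ be the class of infinite, connected, locally finite, transitive, simple graphs. Fix $G=(V,E_G)\in\sG$, with degree $d$ and origin $\id$. We call $G$ \emph{non-amenable} if the edge-boundary of every finite $U\subset V$ has size at least $c|U|$, for some fixed $c>0$.

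A \emph{walk} is a sequence $\om=(\om_0,\dots,\om_n)$ of successively adjacent vertices. Its length is $|\om|=n\ge0$, and its reversal is $\ol\om$. Concatenation is written as a product. Let $\Si$ be the set of all SAWs, with arbitrary starting vertex, and $\Si_n$ the set of those of length $n$. Put $z=1/\mu\le1$. The \emph{weight} of a SAW $\pi$ is $z^{|\pi|}$. For real $n\ge0$ we write
$$
\chi_n=\sum_{j\le n}\si_jz^j,\qquad\text{so that}\quad\chi_n=e^{o(n)}.
$$

A transitive group $\sH\le\Aut(G)$ is \emph{unimodular} if it satisfies the mass transport principle, that is, $\sum_xf(\id,x)=\sum_xf(x,\id)$ for every $\sH$-invariant $f:V^2\to[0,\oo]$. A group acting on one of its Cayley graphs is unimodular; see \cite[Chap.\ 8]{LyP}. \emph{Except in Theorem \ref{thm:A} and the first paragraph of its proof, we fix a transitive unimodular group $\sH$}, and `invariant' means $\sH$-invariant.

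A \emph{kernel} is an invariant function $F$ from walks to $[0,\oo)$. Its \emph{mass} is $|F|=\sum_{\om:\,\om_0=\id}F(\om)$. Reversals and products of kernels are defined by
$$
\ol F(\om)=F(\ol\om),\qquad (F_1F_2)(\om)=\sum_{\om=\om'\om''}F_1(\om')F_2(\om'').
$$
Summing $F$ over walks from $x$ to $y$ gives a matrix $F(x,y)$, and products of kernels correspond to products of matrices. We write $\|F\|$ for the operator norm of this matrix on $\ell^2(V)$, and $\|F\|_\oo$ for the supremum of its entries. By mass transport, all row and column sums equal $|F|$. Hence
\begin{equation}\label{eq:norms}
\|F\|_\oo\le\|F\|\le|F|=|\ol F|,\qquad \|F_1FF_2\|_\oo\le|F_1|\,\|F\|_\oo\,|F_2|.
\end{equation}
For an invariant set $\sF\subseteq\Si$, let $[\sF]$ be the kernel equal to $z^{|\pi|}$ at $\pi\in\sF$, and to zero elsewhere. Set $T_n=[\Si_n]$.

A kernel $F$ is \emph{stochastic} if $|F|=1$. It then defines a random walk from each vertex, called an \emph{$F$-walk}. An $F_1\cdots F_n$-walk is sampled one factor at a time. By transitivity, invariant events that depend on disjoint intervals of factors are independent. Let $P$ be the kernel of one step of simple random walk. Let $L$ be its lazy version, which gives mass $\frac12$ to the walk of length zero and otherwise equals $\frac12P$. Recall that $G$ is non-amenable if and only if $\|P\|<1$; see \cite[Chap.\ 6]{LyP}.

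If the stochastic kernel $F$ is supported on walks of length at most $n$, then mass transport gives
\begin{equation}\label{eq:visit}
\sum_{y\in V}\PP(\text{an $F$-walk from $y$ visits $v$})\le n+1,\qquad v\in V.
\end{equation}

\begin{lemma}\label{lem:meet}
Let $F_1,F,F_2$ be stochastic kernels, with $F_1$ and $F_2$ supported on walks of length at most $n$. The first and third factors of an $F_1FF_2$-walk share a vertex with probability at most $(n+1)^2\|F\|_\oo$.
\end{lemma}

\begin{proof}
Condition on the first factor. The third starts at any given vertex with probability at most $\|F\|_\oo$. Now apply \eqref{eq:visit} to each vertex of the first.
\end{proof}

A \emph{reduction} of a walk $\om$ is a SAW obtained from it by successively deleting closed subwalks. Chronological loop-erasure is an example. A reduction has the same endvertices as $\om$, and every deleted step lies in some closed subwalk of $\om$. A \emph{reduction} of a stochastic kernel $F$ is the law of a reduction of an $F$-walk, chosen by an invariant and possibly randomized rule. It has the same matrix as $F$.

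\begin{lemma}\label{lem:count}
Let $1\le j\le n$. At most $(edn/j)^j$ walks of length at most $n$ reduce to a given SAW by the deletion of $j$ or fewer steps.
\end{lemma}

\begin{proof}
Such a walk is determined by the times and directions of its deleted steps, and $\sum_{i\le j}\binom nid^i\le(edn/j)^j$.
\end{proof}

\section{The bubble condition and the main theorems}\label{sec:main}

The entry $T_n(x,y)$ is $\mu^{-n}$ times the number of $n$-step SAWs from $x$ to $y$. The \emph{bubble condition} is the statement that
$$
\Bub:=\sum_{x\in V}\Bigl(\sum_{n\ge0}T_n(\id,x)\Bigr)^2<\oo.
$$
Its relevance is well known; see \cite{BFF}, \cite[Sect.\ 1.5]{MS}, and \cite{Hut}. For completeness, the following is proved at the end of this section.

\begin{proposition}\label{prop:bubble}
If $\Bub<\oo$, then \eqref{eq:mf} holds with $C=e^2\Bub^2$.
\end{proposition}

\begin{theorem}[Non-amenable graphs]\label{thm:A}
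Let $G\in\sG$ be non-amenable. There exist $c,C\in(0,\oo)$ such that
$$
\|T_n\|\le Ce^{-cn},\qquad n\ge0.
$$
The bubble condition and the mean-field bounds \eqref{eq:mf} hold on $G$.
\end{theorem}

The operator bound is false on amenable graphs, where $\|T_n\|=|T_n|\ge1$. For these we use a different hypothesis.

\begin{definition}\label{def:dil}
A finitely generated group $\Ga$ is \emph{dilating} if some finite-index subgroup $\Ga_0$ acts on a metric space $(X,\rho)$ in such a way that:
\begin{enumerate}
\item there is a non-zero homomorphism $h:\Ga_0\to\RR$ with $\rho(\g x,\g y)=e^{h(\g)}\rho(x,y)$ for all $\g\in\Ga_0$ and $x,y\in X$,
\item for some $t\in\Ga_0$, the \emph{displacement} $\dis(t):=\sup_x\rho(x,tx)$ is finite and non-zero.
\end{enumerate}
\end{definition}

\begin{theorem}[Dilating groups]\label{thm:B}
The bubble condition and the mean-field bounds \eqref{eq:mf} hold on every locally finite Cayley graph of a dilating group.
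\end{theorem}

There are two principal families of examples.
\begin{enumerate}
\item \emph{Virtually solvable groups of exponential growth.} By a theorem of Groves \cite{Gro}, such a group has a finite-index subgroup that acts on a finitely generated field by affine maps $x\mapsto ax+b$, with an image that is not virtually nilpotent; see \cite[Thm 1.6, Sect.\ 5]{Br}. Some multiplier $a$ is then not a root of unity, and the field embeds in a local field in which $|a|\ne1$, by \cite[Lemma 2.2]{Br}. Take $X$ to be this local field. The image is non-abelian, so it contains a non-trivial translation, and this has finite non-zero displacement.

\item \emph{Wreath products} $\Ga_1\wr\Ga_2$ of finitely generated groups, where $\Ga_1$ is non-trivial and $\Ga_2$ has a non-zero homomorphism $h$ to $\ZZ$. Take the usual action on the finitely supported maps $f:\Ga_2\to\Ga_1$, with $\rho(f,f')=\max\{e^{h(x)}:f(x)\ne f'(x)\}$ for $f\ne f'$. A non-trivial lamp at the identity has displacement $1$.
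\end{enumerate}

A finitely generated linear group is either virtually solvable or contains a non-abelian free group \cite{Tits}, and in the second case its Cayley graphs are non-amenable. The two theorems therefore imply the following.

\begin{corollary}
Let $\Ga$ be a finitely generated group of exponential growth that is either virtually solvable, or linear over some field. Then \eqref{eq:mf} holds on every locally finite Cayley graph of $\Ga$.
\end{corollary}

\begin{proof}[Proof of Proposition \ref{prop:bubble}]
Let $\chi(y)=\sum_n\si_ny^n$ for $0<y<z$. Cut two SAWs from $\id$ at the last vertex of the first that lies on the second. The initial parts have the same endvertices, and the final parts together form a SAW with a marked vertex. By mass transport, $\chi(y)^2\le\Bub\cdot(y\chi(y))'$. Dividing by $(y\chi(y))^2$ and integrating from $y$ to $z$, we find that $\chi(y)\le\Bub/(1-y/z)$. The choice $y=zn/(n+1)$ gives $\chi_n\le e(n+1)\Bub$.

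By submultiplicativity, $w_n:=\si_nz^n$ satisfies $1\le\sqrt{w_n}\le\frac12(w_j+w_{n-j})$ for $0\le j\le n$. Averaging over $j$ gives $\sqrt{w_n}\le e\,\Bub$.
\end{proof}

\section{Chains, pieces, and the gluing theorem}\label{sec:chains}

A stochastic kernel $\nu$ on SAWs is \emph{$(K,\eps)$-bounded} if the positive part of $\nu-K[\Si]$ has mass at most $\eps$. This holds if a $\nu$-walk $\xi$ can be constructed together with an event $\Omega$ such that $\PP(\Omega)\ge1-\eps$ and $\PP(\Omega,\,\xi=\eta)\le Kz^{|\eta|}$ for all $\eta$.

\begin{definition}\label{def:chain}
A \emph{chain} is a stochastic kernel $Q$ supported on walks of bounded length. It has \emph{cost} $\kappa$ if $Q^N$ has an $(e^{\kappa N},\eps_N)$-bounded reduction, where $\eps_N\to0$ as $N\to\oo$. Let $g>0$. A chain of cost $\kappa$ is said to be
\begin{enumerate}
\item of \emph{type I} with \emph{gain} $g$, if $\|Q\|\le e^{-g}$,
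\item of \emph{type II} with \emph{gain} $g$, if $\sup_Ne^{gN}\|Q^N\|_\oo<\oo$, and $Q^N\le e^{\kappa N}[\Si]$ for all $N$ (so that $\eps_N=0$).
\end{enumerate}
\end{definition}

A cost is an upper bound: a chain of cost $\kappa$ also has every larger cost.

\begin{lemma}\label{lem:pos}
No chain has a negative cost.
\end{lemma}

\begin{proof}
If the walks of $Q$ have length at most $\ell_0$, then $1-\eps_N\le e^{\kappa N}\chi_{\ell_0N}=e^{\kappa N+o(N)}$.
\end{proof}

In this section and the next, $Q$ is a chain of either type, with cost $\kappa$ and gain $g$, whose walks have length at most $\ell_0$. In both cases $\|Q^N\|_\oo\le Ce^{-gN}$, so that $G$ has exponential growth. The integer $M$ is large, and $O(\cdot)$, $o(\cdot)$ refer to the limit $M\to\oo$. Constants may depend on $G$, $Q$, $\kappa$, and $g$.

Define
$$
k=\lceil100g^{-1}\log M\rceil,\qquad S=\frac1{\ell_0}\sum_{j=1}^{\ell_0}P^j,\qquad A=SQ^k.
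$$
An $A$-walk is called an \emph{arm}. Its length lies between $1$ and $\ell:=(k+1)\ell_0=O(\log M)$, and
\begin{equation}\label{eq:A}
\|A\|_\oo\le CM^{-100},\qquad\text{with }\|A\|\le M^{-100}\text{ in type I}.
\end{equation}
For $a\in U\subset V$, let $\es_U(a)$ be the probability that an arm from $a$ avoids $U$ at all strictly positive times. The next lemma is a capacity estimate of a standard kind; compare \cite{BNP}.

\begin{lemma}\label{lem:exp}
There exists $c>0$ such that the following holds, with $\de=c$ in type I and $\de=c/\log M$ in type II. Every $U\subset V$ with $|U|\le M+1$ contains at least $\de|U|$ vertices $a$ with $\es_U(a)\ge2\de$.
\end{lemma}

\begin{proof}
Let $U^+$ be the set of vertices within distance $\ell_0$ of $U$. Starting at $y\in U^+$, concatenate infinitely many $Q$-walks, with final vertices $X_1,X_2,\dots$. Let $e(y)$ be the probability that no $X_n$ lies in $U^+$. With $\mathsf G=\sum_{n\ge0}Q^n$, a last-exit decomposition gives
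$$
|U^+|=\sum_{x,y\in U^+}\mathsf G(x,y)e(y).
$$
In type I, the right side is at most $(1-e^{-g})^{-1}|U^+|^{1/2}(\sum_ye(y))^{1/2}$, whence $\sum_ye(y)\ge c'|U|$. In type II,
$$
\sum_{x\in U^+}\mathsf G(x,y)\le\sum_{n\ge0}\min\{1,CMe^{-gn}\}=O(\log M),
$$
whence $\sum_ye(y)\ge c'|U|/\log M$.

Every vertex of the infinite walk, including $y$, is within distance $\ell_0$ of some $X_n$ with $n\ge1$. On the event defining $e(y)$, the whole walk therefore avoids $U$. If $e(y)>0$, take a shortest path from $U$ to $y$. It has between $1$ and $\ell_0$ steps, and an $S$-walk follows it with probability at least $\ell_0^{-1}d^{-\ell_0}$. Thus, for suitable $c$,
$$
\sum_{a\in U}\es_U(a)\ge\ell_0^{-1}d^{-\ell_0}\sum_ye(y)\ge3\de|U|.
$$
The claim follows since $\es_U\le1$.
\end{proof}

A vertex $a$ of a SAW $\pi$ is \emph{exposed} in $\pi$ if $\es_\pi(a)\ge\de$. It is then exposed in every subwalk of $\pi$ that contains it. Two vertices are \emph{close} if independent arms from them share a vertex with probability exceeding $\frac12\de^2$. Each vertex is close to itself. By \eqref{eq:visit}, it is close to at most
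$$
r:=2(\ell+1)^2\de^{-2}=O(\log^4M)
$$
vertices.

\begin{definition}
A \emph{piece} is a SAW of length at most $M$ whose endvertices are exposed in it and are not close. We write $E=[\{\text{pieces}\}]$.
\end{definition}

The following observation will be used several times. Among any $u$ exposed vertices of a SAW of length at most $M$, there are at least $u/r$ of which no two are close, and the subwalk between any two of these is a piece.

Pieces are to be connected by \emph{joints}, that is, by $J$-walks with $J:=AL\ol A$. A joint has length at most $2\ell+1$.

\begin{lemma}\label{lem:joint}
The kernel $J$ has a $(K,o(\de^4))$-bounded reduction $\nu$, where
$$
1\le K=M^{200\kappa/g+o(1)}.
$$
\end{lemma}

\begin{proof}
Let $\om$ be a joint, sampled according to $J=SQ^kL\ol Q^kS$. Let $\nu_k$ be the reduction of $Q^k$ in Definition \ref{def:chain}. Reduce the parts of $\om$ corresponding to $Q^k$ and $\ol Q^k$, so as to obtain an $S\nu_kL\ol\nu_kS$-walk $\zeta$. Let $\nu$ be the law of the loop-erasure of $\zeta$.

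Suppose that $\om$ has a closed subwalk of length at least $\sqrt k$. Then two of its $2k+3$ factors meet, although they are separated by at least $c\sqrt k$ consecutive factors $Q$ or by as many consecutive factors $\ol Q$. By Lemma \ref{lem:meet} and \eqref{eq:norms}, this has probability at most $Ck^2e^{-c'\sqrt k}=o(\de^4)$.

Outside this event, all closed subwalks of $\zeta$ are shorter than $\sqrt k$. None is contained in either of the two reduced parts, since these are self-avoiding. Each therefore contains one of the boundedly many times belonging to the factors $S$, $L$, $S$. Hence loop-erasure deletes $O(\sqrt k)$ steps. By Lemma \ref{lem:count}, a given SAW $\eta$ arises in this way from at most $e^{o(k)}$ walks $\zeta$, and each $\zeta$ has at most $(2\ell+2)^4$ divisions into five parts.

Discard the excess of $\nu_k$ and $\ol\nu_k$ over $e^{\kappa k}[\Si]$. This removes probability at most $2\eps_k$, which is $o(\de^4)$ in either type. Each sequence of five parts leading to $\eta$ then has probability at most $e^{2\kappa k}\mu^{2\ell_0+1}z^{|\eta|}$. We may thus take $K=e^{2\kappa k+o(k)}$, and $K\ge1$ since $\kappa\ge0$.
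\end{proof}

Call a SAW $\eta$ \emph{regular} if $M^{-1}z^{|\eta|}\le\nu(\eta)\le2Kz^{|\eta|}$, and let $W=[\{\text{regular SAWs}\}]$. By Lemma \ref{lem:joint},
\begin{equation}\label{eq:irreg}
\PP(\text{a $\nu$-walk is not regular})\le M^{-1}\chi_{2\ell+1}+o(\de^4)=o(\de^4).
\end{equation}
Since $W\le M\nu$, and $\nu$ has the same matrix as $J$, we have by \eqref{eq:A} that
\begin{equation}\label{eq:W}
\|W\|_\oo\le CM^{-99},\qquad\text{with }\|W\|\le M^{-199}\text{ in type I}.
\end{equation}

A piece is \emph{irreducible} if it cannot be written as $\pi\eta\pi'$ with $\pi,\pi'$ pieces and $\eta$ regular. Let $I=[\{\text{irreducible pieces}\}]$. Then
\begin{equation}\label{eq:EI}
0\le E-I\le EWE,\qquad E\le\sum_{j\ge0}I(WI)^j,
\end{equation}
where the last inequality follows by induction on the length of a piece.

\begin{theorem}[Gluing theorem]\label{thm:glue}
Let $\sF$ be a non-empty invariant set of pieces, and let $Z=|[\sF]|$. Assume that either
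\begin{enumerate}
\item the members of $\sF$ have equal length, or
\item they are irreducible, and their lengths lie in $(n/2,n]$ for some $n$.
\end{enumerate}
There exists a chain $R$ with $\|R\|\le2\de^{-2}\|A\|^2$ and with cost $\log(K/Z)+o(\log M)$, where the error term is uniform in $\sF$.
\end{theorem}

The proof is given in Section \ref{sec:glue}. We record first three consequences, of which the last is a rough bound of Hammersley--Welsh type.

\begin{proposition}\label{prop:rough}
We have that
$$
|E|\le KM^{1+o(1)},\qquad|I|\le KM^{o(1)},\qquad\log\chi_M\le(\log M)^C.
$$
\end{proposition}

\begin{proof}
By Lemma \ref{lem:pos}, every set $\sF$ as in Theorem \ref{thm:glue} has $Z\le KM^{o(1)}$. The pieces fall into $M$ classes of kind (a), and the irreducible pieces into $O(\log M)$ classes of kind (b). This proves the first two bounds.

For $n\le M$, let $\psi_n$ be the total weight of the SAWs from $\id$ of length at most $n$ in which $\id$ is exposed. Every SAW of length at most $M$ has an exposed vertex. Cutting there and using mass transport, we obtain $\chi_M\le\psi_M^2$.

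Let $n\ge4r/\de$, and consider a SAW counted by $\psi_n$ with length exceeding $n/2$. At least $\de n/2-r\ge\de n/4$ of its exposed vertices are not close to $\id$. Cutting at the last of these yields a piece, followed by a SAW of length at most $(1-\de/4)n$ with exposed initial vertex. Therefore,
$$
\psi_n\le(1+|E|)\,\psi_{(1-\de/4)n}.
$$
Iterate this $O(\de^{-1}\log M)$ times, and use the bound $\psi_n\le d^{n+1}$ once $n<4r/\de$.
\end{proof}

\section{Proof of Theorem \ref{thm:glue}}\label{sec:glue}

\subsection*{The new chain}
Let $F=[\sF]/Z$ and $\Lambda=2\de^{-2}$. Sample an $F$-walk $\pi$. Given $\pi$, sample arms $\al$ and $\al'$ from its initial and final vertices, conditioned to be disjoint from one another and to avoid $\pi$ at strictly positive times. Since $\pi$ is a piece, the conditioning event has probability at least $\de^2-\frac12\de^2=\Lambda^{-1}$.

This defines an invariant weight on the triples $(\ol\al,\pi,\al')$, which we call \emph{blocks}. The total weight is $1$ when $\pi$ starts at $\id$. By mass transport, it is also $1$ when $\ol\al$ starts at $\id$. We thus obtain a stochastic kernel $B$ with
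\begin{equation}\label{eq:dom}
B\le\Lambda\,\ol AFA,
\end{equation}
and this inequality holds triple by triple. Set $R=BL$. Its walks have length at most $2M$, and $\|R\|\le\Lambda\|A\|^2$.

We shall need the estimate
\begin{equation}\label{eq:nash}
\|R^j\|_\oo\le Cj^{-10},\qquad j\ge1,
\end{equation}
with $C$ depending on $G$ only. It follows by Nash's argument. A transitive graph of exponential growth satisfies the Nash inequality of every dimension; see \cite[Thm 4.18, Prop.\ 14.1]{Woess}. In dimension $40$, this states that $\langle f,(1-P)f\rangle\ge c\|f\|_2^{21/10}$ for finitely supported probability vectors $f$. Now $\|B\|\le1$, and $\|fL\|_2^2\le\|f\|_2^2-\frac12\langle f,(1-P)f\rangle$. Thus $u_j:=\|(R^{j-1}B)(\id,\cdot)\|_2^2$ satisfies $u_{j+1}\le u_j-\frac12cu_j^{21/20}$. Hence $u_j\le Cj^{-20}$, and \eqref{eq:nash} follows.

Let $Y$ be an $R^N$-walk from $\id$, with $i$th factor $\ol\al_i\pi_i\al_i'\lambda_i$, where $\lambda_i$ is the lazy step. We refer to both $\ol\al_i$ and $\al_i'$ as arms. For $1\le i<N$, replace the joint $\al_i'\lambda_i\ol\al_{i+1}$ by a reduction $\eta_i$, using the rule of Lemma \ref{lem:joint} independently for each $i$. The sequence
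\begin{equation}\label{eq:record}
(\ol\al_1,\ \pi_1,\ \eta_1,\ \pi_2,\ \dots,\ \eta_{N-1},\ \pi_N,\ \al_N'\lambda_N)
\end{equation}
is called the \emph{record}. Let $\zeta$ be its concatenation, and $\xi$ the loop-erasure of $\zeta$. Then $\xi$ is a reduction of $Y$, and we shall use it to bound the cost of $R$. In what follows, $M$ is large and fixed, and $N\to\oo$.

\subsection*{Few joints are irregular}
By \eqref{eq:irreg} and \eqref{eq:dom}, each $\eta_i$ is irregular with probability at most $\Lambda^2o(\de^4)$. Choose $\eps=\eps(M)>0$ to be at least twice this bound, in such a way that $\eps\to0$ as $M\to\oo$. The events in question are independent when their indices differ by two or more. Hence, with probability tending to $1$, at most $\eps N$ of the $\eta_i$ are irregular.

\subsection*{Few steps are erased}
For $i\le j$, let $D_{ij}$ be the event that $Y$ has a closed subwalk that starts in the $i$th factor, ends in the $j$th, and contains an entire arm. The first arm that it contains is one of $\ol\al_i$, $\al_i'$, $\ol\al_{i+1}$. The part of the $i$th factor before that arm meets the part of the $j$th factor after it. Apply \eqref{eq:dom} to the (at most three) factors involved. By Lemma \ref{lem:meet}, \eqref{eq:norms}, and \eqref{eq:A},
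$$
\PP(D_{ij})\le3\Lambda^3(2M+1)^2\|A\|_\oo\le M^{-97}.
$$
By Lemma \ref{lem:meet} and \eqref{eq:nash}, we have also that $\PP(D_{ij})\le CM^2(j-i+1)^{-10}$. Taking the geometric mean,
\begin{equation}\label{eq:D}
\PP(D_{ij})\le CM^{-47}(j-i+1)^{-5}.
\end{equation}

A non-trivial closed subwalk of $\zeta$ gives rise to a closed subwalk of $Y$ with the same first and last steps. The latter is not contained in a joint, since the $\eta_i$ are self-avoiding. If it contains no entire arm, it lies in a block or in $\al_N'\lambda_N$. Within a block, the conditioning allows closed subwalks only inside a single arm, and every arm other than $\ol\al_1$ and $\al_N'$ belongs to a joint. It follows that
$$
|\zeta|-|\xi|\le2\ell+1+\sum_{i\le j}2M(j-i+1)1(D_{ij}).
$$
By \eqref{eq:D}, the sum has mean at most $CM^{-46}N$, and its terms with $j-i>u$ have total mean at most $CNu^{-3}$. For each fixed value of $j-i$, the indicators are identically distributed and finitely dependent, so they obey the weak law of large numbers. Therefore $|\zeta|-|\xi|\le N/M$ with probability tending to $1$.

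Let $\Omega$ be the event that $|\zeta|-|\xi|\le N/M$ and that at most $\eps N$ of the $\eta_i$ are irregular. We have shown that $\PP(\Omega)\to1$.

\subsection*{The probability of a record}
Fix a SAW $\eta$, and a record for which $\Omega$ occurs and $\xi=\eta$. By \eqref{eq:dom}, its probability is at most $\Lambda^N\prod_iF(\pi_i)\prod_i\nu(\eta_i)$. For regular $\eta_i$, we have $\nu(\eta_i)\le2Kz^{|\eta_i|}$. For irregular $\eta_i$, and for the two extreme entries of \eqref{eq:record}, we use the fact that $1\le M^Cz^{|\om|}$ when $|\om|\le2\ell+1$. Since $z^{|\zeta|}\le z^{|\eta|}$, the probability is at most
\begin{equation}\label{eq:prob}
(2\Lambda K/Z)^N\,M^{C(\eps N+2)}\,z^{|\eta|}.
\end{equation}

\subsection*{The number of records}
By Lemma \ref{lem:count}, for $N\ge M$ there are at most $(4edM^2)^{N/M}\le e^N$ possibilities for $\zeta$. Fix one of them. There are at most $2^N$ choices for the set of irregular indices, and at most $(2\ell+2)^N$ choices for the lengths of $\ol\al_1,\eta_1,\dots,\eta_{N-1}$. It remains to choose the lengths of $\pi_1,\pi_2,\dots$ in turn. In case (a) these are prescribed. In case (b), we allow $M$ choices when $i=N$ or $\eta_i$ is irregular, and we claim that there are at most $2\ell+2+r$ choices otherwise.

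To see this, note that the time at which $\pi_i$ begins is already determined. Consider all the ways in which $\zeta$, read from that time, begins with a walk $\pi\eta'\pi'$, where $\pi,\pi'\in\sF$ and $\eta'$ is regular. Fix one with $|\pi|$ minimal, and let $\tilde\pi\in\sF$ be the first term of another. At most $2\ell+2$ of the possible values of $|\tilde\pi|$ are less than or equal to $|\pi\eta'|$. Suppose that $|\tilde\pi|$ is larger. Since $|\tilde\pi|\le n<|\pi|+|\pi'|$, we have $\tilde\pi=\pi\eta'\beta$ for some initial segment $\beta$ of $\pi'$.

The first vertex of $\beta$ is exposed in $\pi'$, and its last vertex is exposed in $\tilde\pi$. Both are therefore exposed in $\beta$. However, $\beta$ is not a piece, because $\tilde\pi$ is irreducible. Its last vertex must therefore be close to its first. As $\pi'$ is self-avoiding, this leaves at most $r$ values for $|\beta|$, and the claim is proved.

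The number of records is thus at most $(\log M)^{CN}M^{\eps N+1}$. On multiplying by \eqref{eq:prob}, we find for all large $N$ that
$$
\PP(\Omega,\,\xi=\eta)\le\exp\bigl\{N\bigl[\log(K/Z)+o(\log M)\bigr]\bigr\}\,z^{|\eta|},
$$
where the error term depends on none of $N$, $\eta$, $\sF$. This is the required bound on the cost.\qed

\section{Proof of Theorem \ref{thm:A}}\label{sec:pfA}

Suppose first that $\Aut(G)$ is not unimodular, and let $\Delta$ be its modular function. Hutchcroft \cite{Hut} proved that \eqref{eq:mf} holds, and that $\sum_xT_n(\id,x)\Delta(\id,x)^{1/2}$ decays exponentially in $n$ (Theorems 1.3 and 1.5 of the arXiv version). This sum bounds $\|T_n\|$, by the Schur test with test function $\Delta(\id,\cdot)^{1/2}$. Since $\Bub\le(\sum_n\|T_n\|)^2$, the theorem holds in this case.

Now let $\sH=\Aut(G)$ be unimodular. By the last inequality and Proposition \ref{prop:bubble}, it suffices to show that $\|T_n\|$ decays exponentially. As $T_{m+n}\le T_mT_n$, this can fail only if
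\begin{equation}\label{eq:contra}
\|T_n\|\ge1,\qquad n\ge1.
\end{equation}

\begin{proposition}\label{prop:improve}
Assume \eqref{eq:contra}. If there is a chain of type I with cost $\kappa$ and gain $g$, then there is one with cost $\kappa'$ and gain $g'$ satisfying
$$
\frac{\kappa'}{g'}\le\frac\kappa g-\frac1{400}.
$$
\end{proposition}

\begin{proof}
Apply Section \ref{sec:chains} to the given chain. Every $M$-step SAW has $s=\lceil\de M/r\rceil=M^{1-o(1)}$ exposed vertices of which no two are close. By cutting at any $j+1$ of them,
$$
\binom s{j+1}T_M\le\Bigl(\sum_{n\le M}T_n\Bigr)E^j\Bigl(\sum_{n\le M}T_n\Bigr).
$$
Hence $(s/(j+1))^{j+1}\le\chi_M^2\|E\|^j$, by \eqref{eq:contra}. Take $j=\lfloor M^{1/10}\rfloor$. By Proposition \ref{prop:rough},
$$
\|E\|\ge M^{9/10-o(1)}.
$$
If $\|I\|\le M^{3/4}$, then \eqref{eq:W} and \eqref{eq:EI} give $\|E\|\le2M^{3/4}$, which is false for large $M$. Thus $|I|\ge\|I\|>M^{3/4}$. On dividing the irreducible pieces into dyadic classes according to length, we find a set $\sF$ as in Theorem \ref{thm:glue}(b) with $Z\ge M^{2/3}$.

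By \eqref{eq:A} and Lemma \ref{lem:joint}, the resulting chain $R$ is of type I, with gain and cost
$$
g'=200\log M-\log(2\de^{-2}),\qquad\kappa'=\Bigl(\frac{200\kappa}g-\frac23+o(1)\Bigr)\log M.
$$
Here $\de$ does not depend on $M$. Therefore $\kappa'/g'\to\kappa/g-\frac1{300}$, and it suffices to take $M$ large.
\end{proof}

Since $G$ is non-amenable, $P$ is a chain of type I with gain $-\log\|P\|>0$. It has cost $\log\mu$, because $1\le\mu^Nz^{|\eta|}$ whenever $|\eta|\le N$. Under \eqref{eq:contra}, finitely many applications of Proposition \ref{prop:improve} produce a chain of negative cost, in contradiction of Lemma \ref{lem:pos}. Hence \eqref{eq:contra} is false, and Theorem \ref{thm:A} is proved.\qed

\section{Proof of Theorem \ref{thm:B}: a criterion for the bubble condition}\label{sec:crit}

Theorem \ref{thm:B} follows from Proposition \ref{prop:bubble} and the next two propositions. The first is proved in this section, and the second in Section \ref{sec:bridge}.

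\begin{proposition}\label{prop:crit}
If $G$ has a chain of type II with $\kappa/g\le\frac1{4000}$, then $\Bub<\oo$.
\end{proposition}

\begin{proposition}\label{prop:cheap}
Let $G$ be a locally finite Cayley graph of a dilating group $\Ga$, and let $\sH=\Ga$. There exists $g>0$ such that, for every $\kappa>0$, there is a chain of type II with cost $\kappa$ and gain $g$.
\end{proposition}

Apply Section \ref{sec:chains} to a chain as in Proposition \ref{prop:crit}, so that $K\le M^{1/20+o(1)}$. By Proposition \ref{prop:rough}, \eqref{eq:W}, and \eqref{eq:EI}, we have for all large $M$ that
\begin{equation}\label{eq:three}
|I|\le M^{1/10},\qquad|E|\le M^2,\qquad\|E-I\|_\oo\le M^{-90}.
\end{equation}
In particular,
\begin{equation}\label{eq:sets}
\sum_{y\in U}E(x,y)\le2M^{1/10}\qquad\text{for $x\in V$ and }|U|\le M^2.
\end{equation}

To pass from pieces to general SAWs, we must show that the ends of a SAW are seldom enclosed by the rest of it. Let $m=\lfloor M^{1/3}\rfloor$. A SAW $\pi$ with $M^{1/2}\le|\pi|\le M$ is called \emph{good} if its first $m+1$ vertices include one that is exposed in $\pi$, and so do its last $m+1$ vertices. Otherwise it is called \emph{bad}.

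\begin{lemma}\label{lem:bad}
For large $M$, the bad SAWs from $\id$ have total weight at most $M^{-20}$.
\end{lemma}

\begin{proof}
By reversal, and at the price of a factor $2$, it suffices to consider SAWs $\pi=\pi'\pi''$ such that $|\pi''|=m$ and no vertex of $\pi''$ is exposed in $\pi$. Fix $\pi'$, and let $U$ be the set of vertices from which an arm meets $\pi'$ with probability exceeding $\de$. By \eqref{eq:visit}, $|U|\le(M+1)(\ell+1)/\de\le M^2$.

By Lemma \ref{lem:exp}, at least $\de m$ vertices $a$ of $\pi''$ satisfy $\es_{\pi''}(a)\ge2\de$. Each lies in $U$, since it would otherwise be exposed in $\pi$. Among them are $s=\lceil\de m/r\rceil=M^{1/3-o(1)}$ vertices of which no two are close. Cutting $\pi''$ at any $j+1$ of these produces two SAWs separated by $j$ pieces, each of which ends in $U$.

Take $j=\lfloor M^{1/10}\rfloor$, so that $\binom s{j+1}\ge M^{j/5}$. By \eqref{eq:sets}, the possible $\pi''$ have total weight at most
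$$
\binom s{j+1}^{-1}\chi_M^2\,(2M^{1/10})^j\le\chi_M^2e^{-j}.
$$
Summing over $\pi'$ gives the bound $2\chi_M^3e^{-j}$, and the claim follows by Proposition \ref{prop:rough}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
Let $a$ and $b$ be the first and last exposed vertices of a good SAW $\pi$. There are at least $(\de|\pi|-2r)/r$ further exposed vertices that are close neither to one another, nor to $a$ or $b$. Cut $\pi$ at $a$, at $b$, and at any $j\ge1$ of these vertices. The outcome is a sequence of $j+1$ pieces, preceded and followed by SAWs of length at most $m$.

We first take $j=1$. By \eqref{eq:three} and Lemma \ref{lem:bad},
\begin{equation}\label{eq:rec}
\chi_M\le\chi_{M^{1/2}}+M^4\chi_{M^{1/3}}^2+1
\end{equation}
for all $M$ exceeding some $M_0\ge8$. Choose $C\ge15$ such that $\chi_M\le M^C$ for $2\le M\le M_0$. By \eqref{eq:rec} and induction, the same bound holds for all $M\ge2$. Thus $\theta:=\limsup_M\log\chi_M/\log M$ is finite. By \eqref{eq:rec} again, $\theta\le\max\{\theta/2,\,4+2\theta/3\}$, and so
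\begin{equation}\label{eq:poly}
\chi_M\le M^{12+o(1)}.
\end{equation}

Next take $|\pi|=M$ and $j=29$. There are $M^{29-o(1)}$ ways to cut, whence
$$
\|T_M\|_\oo\le M^{-20}+M^{-29+o(1)}\chi_m^2\,\|E^{30}\|_\oo.
$$
We have $\chi_m^2\le M^{8+o(1)}$ by \eqref{eq:poly}. Moreover,
$$
E^{30}=I^{30}+\sum_{i=0}^{29}I^i(E-I)E^{29-i},
$$
so that $\|E^{30}\|_\oo\le M^3+30M^{58-90}$ by \eqref{eq:norms} and \eqref{eq:three}. Therefore $\|T_M\|_\oo\le M^{-18+o(1)}$. Together with \eqref{eq:poly}, this gives
$$
\Bub\le2\sum_{n\ge0}\|T_n\|_\oo\,\chi_n<\oo,
$$
as required.
\end{proof}

\section{Proof of Theorem \ref{thm:B}: chains of bridges}\label{sec:bridge}

It remains to prove Proposition \ref{prop:cheap}. The group $\Ga$ acts on $G$ by left-multiplication. Let $\Ga_0$, $h$, $t$ be as in Definition \ref{def:dil}. For $\g,\g'\in\Ga_0$, we have $\dis(\g^{-1})=\dis(\g)$ and
\begin{equation}\label{eq:dis}
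\dis(\g\g')\le\dis(\g)+\dis(\g'),\qquad\dis(\g\g'\g^{-1})=e^{h(\g)}\dis(\g').
\end{equation}
Hence
\begin{equation}\label{eq:comm}
0<\dis(sts^{-1}t^{-1})<\oo\qquad\text{if }h(s)\ne0.
\end{equation}
We may take $s$ in the normal core of $\Ga_0$ in $\Ga$, and the commutator then lies in the core also. We may therefore assume that $\Ga_0$ is normal.

\subsection*{A height function}
The following construction adapts the harmonic height functions of \cite{GL2}. We use vector-valued heights in order to break ties without altering $h$.

Let $t_1=\id,t_2,\dots,t_m$ be coset representatives of $\Ga_0$. Extend $h$ to $\Ga$ in such a way that $h(\g x)=h(\g)+h(x)$ for $\g\in\Ga_0$ and $x\in\Ga$. Such extensions form a finite-dimensional affine space, and we choose one that minimizes $\sum_i\sum_{y\sim t_i}(h(y)-h(t_i))^2$. This quantity is unchanged by adding a constant to $h$, so it is stationary under the addition of any $\Ga_0$-invariant function. That is, $h$ is harmonic. Put
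$$
h_i(x)=h(t_ix),\qquad H=(h_1,\dots,h_m):\Ga\to\RR^m,
$$
and order $\RR^m$ lexicographically. Each $h_i$ is harmonic. By normality, the differences $H(x)-H(y)$ are $\Ga_0$-invariant. The next lemma is the counterpart of \cite[Prop.\ 3.2]{GL}.

\begin{lemma}\label{lem:link}
For $v,w\in\Ga$, there is a SAW $(\pi_0,\dots,\pi_n)$ from $v$ to $\Ga_0w$ such that $h(\pi_0)<h(\pi_n)$, and $H(\pi_0)<H(\pi_i)<H(\pi_n)$ for $0<i<n$.
\end{lemma}

\begin{proof}
The \emph{rank} of a vertex $x$ is the least $i$ such that $h_i(y)\ne h_i(x)$ for some neighbour $y$. The vertices of rank $1$ form a non-empty $\Ga_0$-invariant set. For each $x$, this set contains some $t_ix$, so every vertex has a rank. By harmonicity, a vertex of rank $i$ has a neighbour at which $h_1,\dots,h_{i-1}$ are unchanged and $h_i$ is larger. The increase is bounded away from zero, since there are finitely many $\Ga_0$-orbits of edges, and the neighbour has rank at most $i$.

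Take such steps repeatedly from $v$. The rank settles at some value $i$, after which $h_i\to\oo$. If $i>1$, stop at a late time and follow a shortest path to a vertex of smaller rank. This path has bounded length, and $h_1,\dots,h_{i-1}$ are constant on it. If the stopping time is late enough, we therefore have $H>H(v)$ on the path. Now resume the earlier steps. After at most $m$ rounds, we obtain an infinite walk from $v$ along which $h\to\oo$, and on which $H>H(v)$ after time $0$. There is likewise a walk from $w$ along which $h\to-\oo$, and on which $H<H(w)$ after time $0$.

Stop each of these walks when $h$ has first changed by at least $u$. Translate the second by an element of $\Ga_0$ so that their final vertices are within bounded distance, and join these vertices by a shortest path. For large $u$, the loop-erasure of the resulting walk from $v$ to $\Ga_0w$ has the stated properties.
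\end{proof}

\subsection*{Bridges}
A \emph{bridge} is a SAW $(\pi_0,\dots,\pi_n)$ from $\id$ to $\Ga_0$, with $n\ge1$, such that $H(\pi_0)<H(\pi_i)\le H(\pi_n)$ for $1\le i\le n$. Regarded as words in the generators, the bridges are closed under concatenation. A bridge is \emph{prime} if it is not a concatenation of two bridges. As in \cite{Kes}, each bridge has a unique factorization into primes, obtained by cutting it at all the times at which it splits into two bridges.

\begin{lemma}\label{lem:kesten}
The prime bridges have total weight at least $1$.
\end{lemma}

\begin{proof}
We use the decomposition of \cite{HW}. Call a SAW a \emph{weak bridge} if $H(\pi_0)\le H(\pi_i)\le H(\pi_n)$ for all $i$, and call $H(\pi_n)-H(\pi_0)$ its \emph{span}. Let $\sB$ be the set of $\Ga_0$-orbits of weak bridges, and let $\beta=\sum_{b\in\sB}z^{|b|}$.

Consider a SAW from a given vertex $x$ on which $H\ge H(x)$. Cut it at the last maximum of $H$, then at the last minimum of the remainder, then at the last maximum of the remainder, and so on. The parts are alternately weak bridges and reversed weak bridges, and their spans decrease strictly from the second part onwards. The SAW is therefore determined by the orbit of its first part together with a finite subset of $\sB$. Such SAWs have total weight at most $\beta\prod_{b\in\sB}(1+z^{|b|})\le\beta e^\beta$. On cutting an arbitrary SAW at a minimum of $H$, we deduce that $\sum_n\si_nz^n\le m(\beta e^\beta)^2$. Since $\si_nz^n\ge1$, we have $\beta=\oo$.

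By Lemma \ref{lem:link}, a suitable translate of any weak bridge can be extended at both ends to a bridge, using SAWs that depend only on the cosets of its endvertices. The total weight of the bridges is therefore infinite. It would be finite if the total weight of the primes were less than $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cheap}]
By Lemma \ref{lem:link}, there is a bridge $u$ whose final vertex $s$ satisfies $h(s)>0$. Concatenate $n$ copies of $u$, a word representing $t$, and $n$ further copies of $u$. For large $n$, the loop-erasure of this walk is a bridge $v$ ending at $s^nts^n$. Fix such an $n$ with $(2n+1)h(s)+h(t)\ge\log3$. The bridges $uv$ and $vu$ each increase $h$ by at least $\log3$. The final vertex of $uv$ is obtained from that of $vu$ by left-multiplication by
$$
\tau=s^n(sts^{-1}t^{-1})s^{-n},
$$
and $0<\dis(\tau)<\oo$ by \eqref{eq:dis}--\eqref{eq:comm}. Let $q$ be the number of prime factors of $uv$, and let $p=z^{|uv|}$. None of these choices depends on $\kappa$.

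Let $\kappa>0$. By Lemma \ref{lem:kesten}, there is a finite set of primes, containing the factors of $u$ and $v$, with total weight $Z\ge e^{-\kappa}$. Let $Q$ give mass $z^{|b|}/Z$ to each member $b$ of this set, and to its translates under $\Ga$. By unique factorization,
$$
Q^N\le Z^{-N}[\Si]\le e^{\kappa N}[\Si].
$$
In particular $Z\le1$, by Lemma \ref{lem:pos}.

Divide the factors of a $Q^N$-walk from $\id$ into $\lfloor N/q\rfloor$ consecutive groups of $q$, and a remainder. Call a group \emph{special} if it spells $uv$ or $vu$. These two words have the same probability, which is at least $p$. Condition on the set of special groups, and on all factors outside them. If there are $j$ special groups, the $2^j$ ways of filling them are equally likely. We claim that they lead to distinct final vertices.

Let $\g_i$ be the vertex at which the $i$th special group begins. The number $h(\g_i)$ does not depend on the filling. Since no bridge decreases $h$, we have $h(\g_{i+1})\ge h(\g_i)+\log3$. Changing the $i$th special group multiplies the final vertex on the left by $\g_i\tau^{\pm1}\g_i^{-1}$, which has displacement $e^{h(\g_i)}\dis(\tau)$. The final vertices of two distinct fillings therefore differ by a product of elements, the largest of whose displacements exceeds the sum of the others. By \eqref{eq:dis}, this product is not the identity, and the claim is proved.

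On averaging $2^{-j}$ over the conditioning, we obtain $\|Q^N\|_\oo\le(1-p)^{\lfloor N/q\rfloor}$. Thus $Q$ is of type II, with cost $\kappa$ and gain $g=p/q$. This completes the proofs of Proposition \ref{prop:cheap} and Theorem \ref{thm:B}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BNP} I. Benjamini, A. Nachmias, and Y. Peres, \emph{Is the critical percolation probability local?}, Probab. Theory Related Fields \textbf{149} (2011), 261--269.

\bibitem{BFF} A. Bovier, G. Felder, and J. Fr\"ohlich, \emph{On the critical properties of the Edwards and the self-avoiding walk model of polymer chains}, Nuclear Phys. B \textbf{230} (1984), 119--147.

\bibitem{Br} E. Breuillard, \emph{On uniform exponential growth for solvable groups}, Pure Appl. Math. Q. \textbf{3} (2007), 949--967; arXiv:math/0602076.

\bibitem{GM} L. A. Gilch and S. M\"uller, \emph{Counting self-avoiding walks on free products of graphs}, Discrete Math. \textbf{340} (2017), 325--332.

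\bibitem{GL2} G. R. Grimmett and Z. Li, \emph{Connective constants and height functions for Cayley graphs}, Trans. Amer. Math. Soc. \textbf{369} (2017), 5961--5980.

\bibitem{GL} G. R. Grimmett and Z. Li, \emph{Locality of connective constants}, Discrete Math. \textbf{341} (2018), 3483--3497; arXiv:1412.0150.

\bibitem{Gro} J. R. J. Groves, \emph{Soluble groups with every proper quotient polycyclic}, Illinois J. Math. \textbf{22} (1978), 90--95.

\bibitem{HW} J. M. Hammersley and D. J. A. Welsh, \emph{Further results on the rate of convergence to the connective constant of the hypercubical lattice}, Quart. J. Math. Oxford \textbf{13} (1962), 108--110.

\bibitem{HS} T. Hara and G. Slade, \emph{Self-avoiding walk in five or more dimensions. I. The critical behaviour}, Comm. Math. Phys. \textbf{147} (1992), 101--136.

\bibitem{Hut} T. Hutchcroft, \emph{Self-avoiding walk on nonunimodular transitive graphs}, Ann. Probab. \textbf{47} (2019), 2801--2829; arXiv:1709.10515.

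\bibitem{Kes} H. Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. \textbf{4} (1963), 960--969.

\bibitem{LLP} F. Lehner, C. Lindorfer, and C. Panagiotis, \emph{Self-avoiding walk is ballistic on graphs with more than one end}, arXiv:2403.13121.

\bibitem{LyP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{MS} N. Madras and G. Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, Boston, 1993.

\bibitem{MW} N. Madras and C. C. Wu, \emph{Self-avoiding walks on hyperbolic graphs}, Combin. Probab. Comput. \textbf{14} (2005), 523--548.

\bibitem{NP} A. Nachmias and Y. Peres, \emph{Non-amenable Cayley graphs of high girth have $p_c<p_u$ and mean-field exponents}, Electron. Commun. Probab. \textbf{17} (2012), no. 57.

\bibitem{OAI} OpenAI, \emph{Nonuniqueness of percolation on nonamenable quasi-transitive graphs}, preprint (2026), \url{https://github.com/openai/math}.

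\bibitem{Pan} C. Panagiotis, \emph{Self-avoiding walks and polygons on hyperbolic graphs}, J. Graph Theory \textbf{106} (2024); arXiv:1908.00127.

\bibitem{Tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972), 250--270.

\bibitem{Woess} W. Woess, \emph{Random Walks on Infinite Graphs and Groups}, Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
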